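\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Exa}[Thm]{Example}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\B{\mathbb B}
\def\e{\epsilon}
\def\db{\bar\partial}
\def\La{\Lambda}
\def\hL{\widehat\Lambda}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\tr{\operatorname{tr}}
\def\supp{\operatorname{supp}}
\newcommand{\no}[1]{\|#1\|}

\begin{document}
\title[Contact invariance of subellipticity]{Contact invariance of subellipticity and Catlin's theorem for indefinite Levi forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that subelliptic estimates for the $\db$-Neumann problem, and for $\db_b$ on smooth generic submanifolds of any codimension, are invariant under holomorphic contact transformations. The order is preserved, the degree is shifted, and nothing is assumed about the Levi form. When the number of negative (or positive) Levi eigenvalues is locally constant, we obtain a necessary and sufficient geometric condition for subellipticity and determine the supremum of the orders.
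\end{abstract}
\maketitle

\section{Introduction}

Let $D$ be a domain of $\C^n$, $n\ge2$, whose boundary is smooth near $z_o$. Throughout the paper $0<\e\le\frac12$. The $\db$-Neumann problem is subelliptic of order $\e$ at $z_o$ in degree $k$ if, for some neighborhood $V$ of $z_o$,
\begin{equation}\label{DN}
|||u|||_\e\lesssim \mathcal Q(u):=\no{\db u}+\no{\db^*u}+\no u
\end{equation}
for all smooth $(0,k)$-forms $u\in \operatorname{Dom}\db^*$ supported in $\bar D\cap V$. Here $|||\cdot|||_\e$ is the tangential Sobolev norm. By Kohn and Nirenberg \cite{KN}, this estimate gives local regularity up to the boundary. One would like to recognize it from the geometry of $\partial D$.

For pseudoconvex domains this was achieved by Kohn \cite{K79} and Diederich--Forn\ae ss \cite{DF78} in the real analytic case, and by Catlin \cite{C83,C87} in the smooth case. An estimate holds in degree $k$ exactly when $k$-dimensional complex varieties have bounded order of contact with the boundary.

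For other domains, condition $Z(k)$ characterizes the order $\frac12$ \cite{H65,FK}. Sufficient conditions for lower orders have been given by means of multipliers \cite{Ho85,Ho91}, weights \cite{He,KZ08} and comparability of eigenvalues \cite{Co}. In particular, Khanh and Zampieri \cite{KZ08} derive \eqref{DN} on $q$-pseudoconvex and $q$-pseudoconcave domains from a family of weights, which they construct for decoupled perturbations. Among the basic examples of such domains are those whose Levi form has a constant number of negative, or of positive, eigenvalues. Already for these, the order of contact with $\partial D$ is not the right invariant (Example~\ref{ex}).

We show that the problem depends only on the position of the conormal bundle in the complex symplectic manifold $T^*\C^n$. It is natural to work in any codimension. Let $M=\{r_1=\dots=r_l=0\}$ be a smooth generic submanifold, so that the $\partial r_j$ are independent. Put $m=n-l$ and
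$$
\La_M=\Big\{(z,\xi):\ z\in M,\ \xi=\sum c_j\partial r_j(z),\ c\in\R^l\setminus0\Big\}\subset T^*\C^n .
$$
The Levi form at $p=(z,\xi)\in\La_M$ is the restriction of $\sum c_j\partial\db r_j$ to $T_z^{1,0}M$. We write $s^-(p)$ and $s^+(p)$ for the numbers of its negative and positive eigenvalues. To $p$ corresponds the characteristic covector $\theta_p=\Im\xi|_{T_zM}$.

\begin{Def}
We say that $M$ is \emph{$\e$-subelliptic at $p$ in degree $k$} if there is a pseudodifferential operator $\Psi$ of order $0$, elliptic at $\theta_p$, such that
\begin{equation}\label{SE}
\no{\Psi u}_\e\lesssim\no{\db_bu}+\no{\db_b^*u}+\no u
\end{equation}
for all smooth $(0,k)$-forms on $M$ supported near $z$. For $k\notin[0,m]$ the condition is vacuously true.
\end{Def}

For any $D=\{r<0\}$, the estimate \eqref{DN} is equivalent to \eqref{SE} at the outward conormal $(z_o,\partial r(z_o))$; see Proposition~\ref{bdry}. By a \emph{contact transformation} we mean a germ of biholomorphism of $T^*\C^n\setminus0$ which preserves $\xi\,dz$. Our main result is the following.

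\begin{Thm}\label{A}
Let $M,M'\subset\C^n$ be smooth generic submanifolds, possibly of different codimensions. Let a contact transformation map the germ $(\La_M,p)$ onto $(\La_{M'},p')$, and let
$$k-s^-(p)=k'-s^-(p').$$
Then $M$ is $\e$-subelliptic at $p$ in degree $k$ if and only if $M'$ is $\e$-subelliptic at $p'$ in degree $k'$.
\end{Thm}

As a consequence, each estimate \eqref{SE} is a $\db$-Neumann estimate on a suitable domain.

\begin{Thm}\label{B}
For every $M$ and $p\in\La_M$ there is a contact transformation which maps $(\La_M,p)$ onto the outward conormal bundle of a smooth domain $D'$ at a point $z_o'$, with the following properties.

(i) The estimate \eqref{SE} holds at $p$ in degree $k$ if and only if \eqref{DN} holds for $D'$ at $z_o'$ in degree $k-s^-(p)$, with the same $\e$.

(ii) $D'$ is pseudoconvex near $z_o'$ if and only if $s^-$ is constant on $\La_M$ near $p$.
\end{Thm}

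These theorems say where the order of contact must be measured. Let $(\hL,\hat p)$ be the image of $(\La_M,p)$ in the projectivized bundle $\mathbb PT^*\C^n$. It is a real submanifold of dimension $2n-1$; for a hypersurface it is Webster's lift \cite{W}. Since $\Re(\xi\,dz)$ vanishes on $T\La_M$, there is a smooth real function $R$, zero on $\hL$, whose differential at the image of each $(z,\xi)\in\La_M$ is a nonzero multiple of $\Re(\xi\,dz)$. Put
$$\rho=|R|+\operatorname{dist}(\cdot,\hL)^2 .$$
Two choices of $R$ differ by a nonvanishing factor and a term $O(\operatorname{dist}^2)$. Hence $\rho$ is well defined, and is preserved by contact transformations, up to bounded factors.

\begin{Def}\label{type}
For $1\le q\le n-1$, the \emph{conormal type} $T_q(M,p)$ is the supremum of the numbers $T$ with the following property. There are $t_j\to0$ and holomorphic maps $\Gamma_j$ of the unit ball $\B^q$ into a chart of $\mathbb PT^*\C^n$ such that $\Gamma_j(0)\to\hat p$ and
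$$
\sup|d\Gamma_j|\lesssim t_j,\qquad |d\Gamma_j(0)v|\ge t_j|v|\ \ (v\in\C^q),\qquad \sup\rho\circ\Gamma_j\lesssim t_j^T .
$$
\end{Def}

\begin{Thm}\label{C}
Assume one of the following on $\La_M$ near $p$:

(i) $s^-$ is constant and $s^-<k\le m$; then put $q=k-s^-$.

(ii) $s^+$ is constant and $0\le k<m-s^+$; then put $q=m-s^+-k$.

\noindent Then a subelliptic estimate holds at $p$ in degree $k$ if and only if $T_q(M,p)<\infty$. More precisely, \eqref{SE} holds for every $\e<1/T_q(M,p)$ and for no $\e>1/T_q(M,p)$. When $M=\partial D$ and $p$ is the outward conormal, the same is true of \eqref{DN}.
\end{Thm}

The rank of the Levi form may vary, and its small eigenvalues need not be comparable. Catlin's characterization is the case $l=1$, $s^-=0$.

\begin{Cor}\label{c1}
Let $s^-$ be constant near $p$.

(i) If $M$ is a hypersurface of finite D'Angelo type at $z_o$, a subelliptic estimate holds at $p=(z_o,\xi)$ in every degree $k\ne s^-$.

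(ii) If $M$ is real analytic and $s^-<k\le m$, a subelliptic estimate holds at $p$ in degree $k$ if and only if some neighborhood of $\hat p$ in $\hL$ contains no complex manifold of dimension $k-s^-$.
\end{Cor}

At points of Levi corank one we get an answer in all degrees with no assumption on nearby points.

\begin{Cor}\label{c2}
Let the Levi form at $p$ have exactly one zero eigenvalue, and put $s=s^-(p)$. In degree $k\ne s,s+1$ the estimate \eqref{SE} holds with $\e=\frac12$. In degree $s+1$ (resp.\ $s$) a subelliptic estimate holds if and only if $T_1(M,p)<\infty$ and $s^-$ (resp.\ $s^+$) is constant near $p$. The supremum of the orders is then $1/T_1(M,p)$.
\end{Cor}

\begin{Exa}\label{ex}
Let $g,b$ be smooth plurisubharmonic functions of $w=(z_2,\dots,z_{n-1})$ with $b(0)=0$, and let
$$D=\{2\Re z_n-e^{-g(w)}|z_1|^2+b(w)<0\}.$$
In the chart $\xi_n=1$, the Legendre transformation $z_1'=-\xi_1$, $\xi_1'=z_1$, $z_n'=z_n+z_1\xi_1$ leads to the pseudoconvex domain
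$$D'=\{2\Re z_n'+e^{g(w)}|z_1'|^2+b(w)<0\}.$$
Thus $D$ has the same estimates in degree $k$ as $D'$ in degree $k-1$. For $n=3$, $g=0$, $b=|z_2|^4$ we have $T_1=4$. So $D$ is subelliptic at $0$ in degree $2$ of every order $<\frac14$, although $\partial D$ contains the curve $z_1=z_2^2$, $z_3=0$.
\end{Exa}

\begin{Rem}
The use of contact transformations to reduce constant $s^-$ to pseudoconvexity, with a shift of degree, comes from the theory of microfunctions; see Schapira \cite{S} and Kashiwara--Schapira \cite{KS}. Proposition~\ref{normal} belongs to that theory. Those results concern sheaf cohomology and do not give Sobolev estimates. The reduction of nondegenerate directions to harmonic oscillators is also classical, see \cite{BdM}. The contribution of this paper is the invariance of the estimates for arbitrary degenerate Levi forms, and the resulting passage to indefinite signature and higher codimension. Theorem~\ref{C} also needs the sharp order in the pseudoconvex case. There the upper bound is Catlin's; for the lower bound we know no published reference, and we include a proof.
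\end{Rem}

\begin{Rem}
Theorem~\ref{C} does not decide the endpoint $\e=1/T_q$, which Theorem~\ref{B} reduces to the pseudoconvex case (cf.\ \cite{CD}). Nor does it cover those domains of \cite{KZ08} on which the relevant number of eigenvalues varies. Theorems~\ref{A} and~\ref{B} do apply to them.
\end{Rem}

Section 2 contains the geometry of conormal bundles. In Section 3 we put the estimates in a form which involves only principal symbols. Theorems~\ref{A} and~\ref{B} are proved in Section 4, Theorem~\ref{C} in Section 5, and the corollaries in Section 6.

\section{Conormal bundles and orders of contact}

We write $A\lesssim B$ when $A\le cB$ with $c$ independent of the forms and small parameters involved, and $A\cong B$ when also $B\lesssim A$.

\begin{Pro}\label{normal}
There is a contact transformation $\chi$ which maps $(\La_M,p)$ onto the outward conormal bundle of a smooth domain $D'$, with $s^-(\chi(p))=0$.
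\end{Pro}

\begin{proof}
Let $H$ be the contact hyperplane $\{\xi\,dz=0\}$ at $\hat p$, with the complex symplectic form $\sigma$ induced by $d\xi\wedge dz$. The space $\ell=H\cap T_{\hat p}\hL$ has real dimension $2n-2$ and is Lagrangian for $\Re\sigma$. It follows that the radical of $\sigma|_\ell$ is $\ell_0=\ell\cap i\ell$. Write $\ell=\ell_0\oplus\ell_1$. Then $H_1=\ell_1\oplus i\ell_1$ is symplectic and $\ell_0$ is a complex Lagrangian subspace of $H_1^\perp$. Choose a complex Lagrangian complement $F_0$ of $\ell_0$ in $H_1^\perp$. Choose also a complex structure $J$ on $\ell_1$ which preserves $\sigma$ and satisfies $\Im\sigma(v,Jv)>0$ for $v\neq0$. Then
$$F=F_0\oplus\{v+iJv:\ v\in\ell_1\}$$
is a complex Lagrangian subspace of $H$, and $F\cap\ell=0$.

By Darboux's theorem, every linear symplectic map of $H$ is induced by a contact transformation. So we may assume that $F$ is tangent to the fiber of $\mathbb PT^*\C^n$. Then $\hL$ projects diffeomorphically onto a real hypersurface $\{r'=0\}$. Since $\Re(\xi\,dz)$ vanishes on it, the transformed $\La_M$ is the conormal bundle of this hypersurface. Choose $r'$ so that $\xi=\partial r'$ at the base point. The projection identifies $\ell\simeq H/F$ with the complex tangent space, and $\sigma|_\ell$ with $-\partial\db r'$. It induces the complex structure $J$ on $\ell_1$. Hence the Levi form has kernel $\ell_0$, and on $\ell_1$ it equals $\frac12\Im\sigma(v,Jv)>0$.
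\end{proof}

For a hypersurface, take $r=2\Re z_n+f(z_1,\dots,z_{n-1},\Im z_n)$ and put $G=(r_{z_j}/r_{z_n})_{j<n}$. In the chart $\xi_n=1$ we have
\begin{equation}\label{rho}
\rho\cong|r(z)|+|\xi-G(z)|^2 .
\end{equation}
Suppose that $\{r<0\}$ is pseudoconvex near $z_o$. Then so are its translates $\{r<c\}$. For a holomorphic map $\gamma$ with bounded differential and values near $z_o$ we claim that
\begin{equation}\label{gauss}
|\db(G\circ\gamma)|^2\lesssim|d(r\circ\gamma)|+|\partial\db(r\circ\gamma)| .
\end{equation}
Indeed, let $X=d\gamma(v)$, $|v|=1$, and $L_j=\partial_{z_j}-G_j\partial_{z_n}$. Then $\bar XG_j=r_{z_n}^{-1}\partial\db r(L_j,\bar X)$. The vector $X$ is within $O(|\partial r(X)|)$ of $\ker\partial r$, and on this space the Cauchy--Schwarz inequality applies to $\partial\db r$.

\begin{Lem}\label{same}
If $M=\partial D$ is pseudoconvex near $z_o$, then $T_q(M,p)$ is unchanged when, in Definition~\ref{type}, we replace $\Gamma_j$, $\hat p$, $\rho$ by maps $\gamma_j:\B^q\to\C^n$, the point $z_o$ and the function $|r|$.
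\end{Lem}

\begin{proof}
Linear maps show that both suprema are at least $2$, so let $T>2$. Given $\Gamma_j=(\gamma_j,\xi_j)$, the map $\xi_j-G\circ\gamma_j$ is $o(t_j)$ and has second derivatives $O(t_j)$ on $\frac12\B^q$. Its differential at $0$ is therefore $o(t_j)$. Hence $|d\gamma_j(0)v|\gtrsim t_j|v|$, and the $\gamma_j$ are admissible.

Conversely, let the $\gamma_j$ be given and let $2<T'<T$. All derivatives of $r\circ\gamma_j$ are locally uniformly bounded. By interpolation, the first two are $O(t_j^{T'})$ on $\frac12\B^q$. By \eqref{gauss} and the sup-norm estimate for $\db$ on the ball, there are holomorphic $\xi_j$ with $\xi_j-G\circ\gamma_j=O(t_j^{T'/2})$ there. The maps $(\gamma_j,\xi_j)$, restricted to $\frac14\B^q$ and rescaled, show that $T_q\ge T'$.
\end{proof}

Thus for pseudoconvex boundaries $T_q$ is Catlin's order of contact of families of complex manifolds.

\section{The basic microlocal estimates}

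We use the semiclassical Weyl calculus $a\mapsto a^w$ on $\R^N$, as in \cite{Zw}. A \emph{symbol} is a smooth function of $(x,\eta)\in T^*\R^N$ all of whose derivatives grow at most like one fixed power of $|(x,\eta)|$. The parameter $h$ runs through a sequence tending to $0$, and $[a^w,b^w]$ has leading term $\frac hi\{a,b\}^w$.

A \emph{system} at a point $\theta\in T^*\R^N$ is an $m$-tuple $\zeta=(\zeta_1,\dots,\zeta_m)$ of germs of smooth complex functions vanishing at $\theta$, such that the differentials of all $\Re\zeta_j,\Im\zeta_j$ are independent and
$$\{\zeta_i,\zeta_j\}=0\quad\text{on }\Sigma:=\{\zeta=0\}.$$
Its \emph{Levi matrix} is $(-\sqrt{-1}\{\zeta_i,\bar\zeta_j\})|_\Sigma$, and $s^-$ denotes the number of its negative eigenvalues. We extend the $\zeta_j$ to symbols and put $d_\zeta=\sum\zeta_j^w\,e_j\wedge$, acting on functions with values in $\bigwedge\C^m$. In general $d_\zeta^2\neq0$.

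\begin{Def}
A family $u_h$ of Schwartz forms is \emph{concentrated} on a compact set $K\subset\Sigma$ if $\no{u_h}=O(1)$, and $\no{b^wu_h}=O(h)$ for every symbol $b$ which vanishes to second order on $\Sigma$ near $K$. The system is \emph{obstructed in degree $k$} if every neighborhood of $\theta$ contains a compact $K\subset\Sigma$ on which there are concentrated families $u_h,w_h$ of degree $k$ with
\begin{equation}\label{pair}
\no{d_\zeta u_h}+\no{d_\zeta^*w_h}=o(h^{1-\e}),\qquad \liminf|(u_h,w_h)|>0 .
\end{equation}
\end{Def}

This does not depend on the extension of $\zeta$. For a concentrated family, $a^wu_h=O(1)$ for every symbol $a$, so the remainders of the calculus cause no loss. Applying the definition to $|b|^2$ we get
\begin{equation}\label{half}
\no{b^wu_h}=O(h^{1/2})\quad\text{if $b=0$ on $\Sigma$ near $K$.}
\end{equation}
The reason for using two families in \eqref{pair} is that the condition becomes independent of the metric on $\C^m$ (Lemma~\ref{inv}).

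On $M$, take coordinates $x$ in which the volume is Lebesgue measure, and an orthonormal frame $\bar L_j$ of $T^{0,1}M$. The \emph{system of $M$} is $\zeta_j=\langle\eta,\bar L_j\rangle$, at the point $\theta_p$. The map $p\mapsto\theta_p$ identifies $\La_M$ with $\Sigma$. Since $\{\zeta_i,\bar\zeta_j\}=\langle\eta,[\bar L_i,L_j]\rangle$, the Levi matrix is the transposed matrix of the Levi form. Microlocally near $\theta_p$ we have $d_\zeta=\frac hi\db_b+O(h)$.

\begin{Pro}\label{crit}
The following are equivalent.

(a) The estimate \eqref{SE} fails at $p$ in degree $k$.

(b) For every neighborhood $U$ of $\theta_p$ there are $k$-forms $v_h$, microlocalized in a compact subset of $U$, with $\no{v_h}=1$ and $\no{d_\zeta v_h}+\no{d_\zeta^*v_h}=o(h^{1-\e})$.

(c) The system of $M$ is obstructed in degree $k$.
\end{Pro}

\begin{proof}
We extend the $\zeta_j$ with compact support and take $U$ small.

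(a)$\Rightarrow$(b). Suppose that (b) fails for $U$, and take a real $\psi\in C_c^\infty(U)$ with $\psi(\theta_p)\ne0$. Then, for all small $h$ and all $v$,
$$h^{1-\e}\no{\psi^wv}\lesssim\no{d_\zeta\psi^wv}+\no{d_\zeta^*\psi^wv}+h^2\no v,$$
since otherwise the normalized forms $\psi^wv$ would give (b). If $\psi_1\in C_c^\infty(U)$ is $1$ near $\supp\psi$, it follows that
$$h^{-\e}\no{\psi^wu}\lesssim\no{\psi^w\db_bu}+\no{\psi^w\db_b^*u}+\no{\psi_1^wu}+h\no u .$$
Square and integrate with respect to $dh/h$. The operator $\int_0^{h_0}h^{-2\e}(\psi^w)^2\,dh/h$ has order $2\e$ and is elliptic at $\theta_p$, while those arising on the right have order $0$. This gives \eqref{SE}.

(b)$\Rightarrow$(c). Let $Y_a$ be the quantizations of the $\Re\zeta_j$ and $\Im\zeta_j$. Then
$$\Box_h:=d_\zeta d_\zeta^*+d_\zeta^*d_\zeta=\Delta+O(h),\qquad \Delta=\sum Y_a^2 .$$
Put $v_h'=\mathbf 1_{[0,h]}(\Box_h)v_h$. As $(\Box_hv_h,v_h)=o(h^{2-2\e})=o(h)$, we have $\no{v_h-v_h'}\to0$. Moreover $\no{d_\zeta v_h'}+\no{d^*_\zeta v_h'}=o(h^{1-\e})$, $\no{\Delta v_h'}=O(h)$ and $\no{Y_av'_h}=O(h^{1/2})$. Therefore
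$$\sum_{a,b}\no{Y_aY_bv_h'}^2=\no{\Delta v_h'}^2+\sum_b([\Delta,Y_b]v_h',Y_bv_h')=O(h^2).$$
Take $\psi\in C_c^\infty(U)$ equal to $1$ near the compact set in (b). If $b$ vanishes to second order on $\Sigma$ near $K=\Sigma\cap\supp\psi$, then $b^w\psi^w=\sum c_{aa'}^wY_aY_{a'}+O(h)$ with $c_{aa'}\in C_c^\infty$. So $u_h=w_h=\psi^wv_h'$ is concentrated on $K$ and satisfies \eqref{pair}.

(c)$\Rightarrow$(a). Suppose that \eqref{SE} holds. Take a real $\psi\in C_c^\infty$, equal to $1$ near $\theta_p$ and supported where $\Psi$ is elliptic. Let $\varphi(x)$ be a cutoff equal to $1$ near the projection of $\supp\psi$. Use the maximal closed extension of the complex $\db_b$ on a coordinate patch. By Friedrichs' lemma,
\begin{equation}\label{fr}
\no{\psi^w\varphi f}\lesssim h^\e(\no{\db_bf}+\no{\db_b^*f}+\no f),\qquad f\in\operatorname{Dom}\db_b\cap\operatorname{Dom}\db_b^* .
\end{equation}
Let $u_h,w_h$ be as in \eqref{pair}, with $\psi=1$ near $K$, and put $u=\varphi\psi^wu_h$, $w=\varphi\psi^ww_h$. Then $(u,w)=(u_h,w_h)+O(h)$ and $\no{\db_bu}+\no{\db_b^*w}=o(h^{-\e})$. Fix $a>0$ and let $\Pi$ be the spectral projection of $\Box_b$ for $[0,a^2h^{-2\e}]$. Write $1-\Pi=\Pi'+\Pi''$, where $\Pi'$ and $\Pi''$ project into the closures of the ranges of $\db_b^*$ and $\db_b$ respectively. Then
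$$\no{\Pi'u}+\no{\Pi''w}\le a^{-1}h^\e(\no{\db_bu}+\no{\db_b^*w})\to0 .$$
By \eqref{fr}, $|(\Pi u,w)|\lesssim\no{\psi^w\varphi\Pi u}\lesssim a+h^\e$. Since $a$ is arbitrary, $(u,w)\to0$. This contradicts \eqref{pair}.
\end{proof}

The next statement is proved in \cite{Kh} for $q$-pseudoconvex and $q$-pseudoconcave boundaries. We need it in general. Put $S_\delta=\{-\delta<r<0\}$.

\begin{Pro}\label{bdry}
The estimate \eqref{DN} is equivalent to \eqref{SE} at $p=(z_o,\partial r(z_o))$. If they fail, then for every neighborhood $V$ of $z_o$ there are $\delta\to0$ and nonzero smooth $k$-forms $u\in\operatorname{Dom}\db^*$, supported in $\bar D\cap V$, with
\begin{equation}\label{test}
\mathcal Q(u)^2\le\delta^{-2\e}\int_{S_\delta}|u|^2 .
\end{equation}
\end{Pro}

\begin{proof}
Use the signed distance $r$ and the nearest boundary point $x$ as coordinates. The normal $(0,1)$ field is a multiple of $\partial_r+iX$, where $X$ is real and tangential and $\theta_p(X)>0$. Split $u$ into its tangential and normal parts $u^\tau,u^\nu$. The coefficients of $u^\nu$ and of $ru$ vanish on $\partial D$, and their Laplacians are $O(\mathcal Q(u))$ in $H^{-1}$. Thus $\no{u^\nu}_1+\no{ru}_1\lesssim\mathcal Q(u)$. We may therefore freeze the coefficients of the vector fields at $r=0$, and we obtain
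\begin{equation}\label{Q}
\mathcal Q(u)\cong\no{\db_bu^\tau}+\no{\db_b^*u^\tau}+\no{(\partial_r+iX)u^\tau}+\no{u^\nu}_1+\no{ru}_1+\no u .
\end{equation}

Assume \eqref{SE}, and decompose $u^\tau$ by a tangential microlocal partition of unity. Near $\theta_p$ we apply \eqref{SE} for each $r$. Away from the directions $\pm\theta_p$ the system $(\db_b,\db_b^*)$ is elliptic. Near $-\theta_p$ the operator $iX$ has positive symbol. For this last piece $f$, G\aa rding's inequality gives
$$\Re((\partial_r+iX)f,f)\ge\tfrac12\no{f|_{r=0}}^2+c|||f|||_{1/2}^2-C\no u^2 .$$
So \eqref{DN} follows from \eqref{Q}.

Assume that \eqref{SE} fails. Take $v_h$ as in Proposition~\ref{crit}(b), and $\psi\in C_c^\infty(U)$ equal to $1$ near its microsupport. Let $t$ be a positive symbol, constant outside a compact set and equal to $\langle\eta,X\rangle$ near $\supp\psi$. For small $h$ we have $0<c\le t^w\le C$. Define a tangential form by
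$$u=\varphi(x,r)\,\psi^we^{rt^w/h}v_h,$$
where $\varphi\in C_c^\infty(V)$ is $1$ near the projection of $\supp\psi$ to $\partial D$. By Duhamel's formula, the commutator of $e^{rt^w/h}$ with $a^w$, $a\in C_c^\infty$, is $O(|r|e^{cr/h})$. Hence
$$\no u^2\cong\int_{S_h}|u|^2\cong h,\qquad|||u|||_\e\gtrsim h^{1/2-\e}.$$
The first two terms on the right of \eqref{Q} are $o(h^{1/2-\e})$, and the others are $O(h^{1/2})$. So \eqref{DN} fails, and \eqref{test} holds with $\delta=h$, whichever defining function is used in $S_\delta$.
\end{proof}

\section{Proof of Theorems \ref{A} and \ref{B}}

We join the systems of $M$ and $M'$ by a finite chain of systems, each of which differs from the next in a single nondegenerate direction. The intermediate systems need not come from CR structures.

Call two systems \emph{equivalent}, along a given identification of their manifolds $\Sigma$, if their functions $s^-$ differ by a constant and the degrees in which they are obstructed differ by the same constant.

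\begin{Lem}\label{inv}
A system is equivalent to its image under a local real canonical transformation. It is also equivalent to any system $\zeta'=g\zeta+O(|\zeta|^2)$, where $g$ is a smooth invertible matrix.
\end{Lem}

\begin{proof}
A germ of canonical transformation is the time-one map of a compactly supported Hamiltonian isotopy, and is quantized by unitary operators for which Egorov's theorem holds with error $O(h)$ \cite[Ch.~11]{Zw}. These preserve concentration and \eqref{pair}.

For the second claim, extend $g$ to an invertible matrix which is constant outside a compact set, and let $A$ be its action on $\bigwedge\C^m$. Then $A(\zeta\wedge u)=g\zeta\wedge Au$. Replace $u_h$ and $w_h$ by $A^wu_h$ and $((A^*)^{-1})^ww_h$. These are concentrated, and all errors in \eqref{pair} are $O(h)$.
\end{proof}

So we may speak of systems on any real symplectic manifold. The \emph{suspensions} of $\zeta$ are the two systems $(\upsilon\mp iy,\zeta)$ on $T^*\R\times T^*\R^N$, where $(y,\upsilon)$ are the coordinates of $T^*\R$. The upper sign adds a positive Levi eigenvalue and the lower sign a negative one.

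\begin{Lem}\label{susp}
A system is equivalent to both its suspensions.
\end{Lem}

\begin{proof}
The operator of the suspension is $d=d_0+d_\zeta$, with $d_0=(\upsilon\mp iy)^we_0\wedge$. The harmonic oscillator $\Box_0=d_0d_0^*+d_0^*d_0$ on $L^2(\R)\otimes\bigwedge\C e_0$ has a one-dimensional kernel. It is spanned by a normalized Gaussian $\gamma_h$, of degree $0$ for the upper sign and $1$ for the lower. The rest of the spectrum lies in $[2h,\infty)$. Put $\iota v=\gamma_h\wedge v$. Up to sign, $\iota$ and $\iota^*$ intertwine $d$ with $d_\zeta$ and $d^*$ with $d_\zeta^*$.

Clearly $\iota^*$ preserves concentration. So does $\iota$. Indeed, a symbol vanishing to second order on $\{0\}\times\Sigma$ is the sum of $b_0(x,\eta)+yb_1(x,\eta)+\upsilon b_2(x,\eta)$ and of multiples of $y^2,y\upsilon,\upsilon^2$. Here $b_0$ vanishes to second order and $b_1,b_2$ to first order on $\Sigma$. Each factor $y$ or $\upsilon$ acting on $\gamma_h$ gives $O(h^{1/2})$, and we apply \eqref{half} to $b_1,b_2$.

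The isometry $\iota$ therefore carries a pair \eqref{pair} to such a pair. For the converse, let $A=d_0^*\Box_0^{-1}$, extended by zero on $\ker\Box_0$. Then $\no A\lesssim h^{-1/2}$, and $1-\iota\iota^*=dA+Ad$ because $A$ anticommutes with $d_\zeta$. For a pair of the suspension we get
$$(u_h,w_h)-(\iota^*u_h,\iota^*w_h)=(Au_h,d^*w_h)+(Adu_h,w_h)=o(h^{1/2-\e}).$$
This tends to $0$ since $\e\le\frac12$.
\end{proof}

\begin{Lem}\label{red}
Suppose that $\{\zeta_1,\bar\zeta_1\}(\theta)\ne0$ and that $\{\zeta_j,\bar\zeta_1\}=0$ on $\Sigma$ for $j\ge2$. Then $\zeta$ is equivalent to the restriction of $(\zeta_2,\dots,\zeta_m)$ to the symplectic submanifold $\{\zeta_1=0\}$.
\end{Lem}

\begin{proof}
By the symplectic tubular neighborhood theorem there are canonical coordinates $(y,\upsilon,x,\eta)$ in which $\zeta_1=a\cdot(\upsilon\mp iy)+O(y^2+\upsilon^2)$, with $a\neq0$. For $j\geq 2$ the brackets of $\zeta_j$ with $\zeta_1$ and $\bar\zeta_1$ vanish on $\Sigma$, so $\partial_y\zeta_j=\partial_\upsilon\zeta_j=0$ there. Thus $\zeta_j-\zeta_j(0,0,x,\eta)$ vanishes to second order on $\Sigma$. Now apply Lemmas~\ref{inv} and~\ref{susp}.
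\end{proof}

We next describe a system by linear data along $\Sigma$. Let $W$ be the complexified tangent bundle of the ambient manifold, restricted to $\Sigma$, with its bilinear symplectic form $\sigma$. Put $S=\C T\Sigma$ and $\mathcal N=S^\perp$. Let $E$ be spanned by the Hamilton fields of the $\zeta_j$. Then
\begin{equation}\label{adm}
E\text{ is isotropic},\qquad\mathcal N=E\oplus\bar E .
\end{equation}
Every section of $\mathcal N$ is the Hamilton field along $\Sigma$ of a function vanishing on $\Sigma$. Hence every subbundle satisfying \eqref{adm} comes from a system, which is unique up to equivalence by Lemma~\ref{inv}. Consider the complex symplectic bundle and the natural map
$$\mathcal V=E^\perp/E,\qquad j:S\to\mathcal V .$$
The rank of $j$ varies with that of the Levi matrix.

\begin{Pro}\label{key}
Let $\zeta,\zeta'$ be two systems. Suppose that there are a diffeomorphism $\kappa:(\Sigma,\theta)\to(\Sigma',\theta')$ and a symplectic bundle isomorphism $g_0:\mathcal V\to\mathcal V'$ over $\kappa$ such that $g_0j=j'd\kappa$. Then the systems are equivalent along $\kappa$.
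\end{Pro}

\begin{proof}
\emph{Step 1: a common phase space.} Suspension does not change $(\Sigma,\mathcal V,j)$. So we may assume that $m=m'$ and that both Levi matrices are nonzero at the base points. The ambient manifolds then have the same dimension. Also $\kappa$ preserves the restriction of $\sigma$, since this is pulled back from $\mathcal V$. By the Darboux--Givental theorem \cite{AG}, such a $\kappa$ extends to a local canonical transformation; no constancy of rank is required. (Use Witt's theorem to extend $\kappa$ to a diffeomorphism which is symplectic at $\theta$. Then use Moser's argument, with a primitive vanishing at the points of $\Sigma$.) We may thus assume $\Sigma=\Sigma'$, $W=W'$ and $g_0j=j'$.

\emph{Step 2: there is a smooth symplectic automorphism $g$ of $W$ with $g|_S=\mathrm{id}$ and $gE=E'$.} We first seek $g:E^\perp\to E'^\perp$ which induces $g_0$ and is the identity on $S$. Such smooth maps exist: any smooth lift of $g_0$ differs from the identity on the subbundle $S$ by a map into $E'$, which can be extended and subtracted. We are still free to add any section of $\operatorname{Hom}(E^\perp/S,E')$, so the value at $\theta$ may be any linear map with these two properties.

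At $\theta$ we have $S\cap E=\ker j=\ker j'=S\cap E'$. Hence we can take this value to map $E$ isomorphically onto $E'$. Then $g$ is invertible near $\theta$, and it preserves $\sigma$ because $g_0$ does. To extend it, choose a complement $C$ of $E$ in $E^\perp$. The bundles $E$ and $E'$ are Lagrangian in $C^\perp$ and $(gC)^\perp$. Choose Lagrangian complements, and map one to the other by the contragredient of $g|_E$.

\emph{Step 3: one transvection.} For a section $b$ of $\mathcal N$ put $\tau_bv=v+\sigma(b,v)b$. This is symplectic and fixes $S$. Write $b=b_0+\bar e$ with $b_0,e\in E$. Call $b$ \emph{good for $E$} if, at $\theta$,
$$\sigma(e,\bar e)\ne0\quad\text{and}\quad\tau_bE\cap\overline{\tau_bE}=0 .$$
We claim that then $E$ and $\tau_bE$ define equivalent systems. Let $F=E\cap\bar e^\perp=E\cap b^\perp$. Then $E=\C e\oplus F$. Since $\tau_b$ fixes $F$, we have $\tau_bE=\C e'\oplus F$ with $e'=\alpha e+\beta\bar e$. The second condition says that $|\alpha|\ne|\beta|$. Represent $e$ by $\zeta_1$ and $F$ by $\zeta_2,\dots,\zeta_m$. Then $e'$ is represented by $\alpha\zeta_1+\beta\bar\zeta_1$, which has the same zero set as $\zeta_1$. Lemma~\ref{red} reduces both systems to the same system.

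\emph{Step 4: factorization.} For $x\in\Sigma$, let $\mathcal G_x$ be the algebraic group of symplectic maps of $W_x$ which fix $S_x$ pointwise. Its Lie algebra is spanned by the maps $\sigma(b,\cdot)b$, $b\in\mathcal N_x$. So it is $\operatorname{Sym}^2\mathcal N_x$, and these algebras form a smooth vector bundle.

The group $\mathcal G_\theta$ is connected. Indeed, it maps onto the symplectic group of $\mathcal N/(\mathcal N\cap S)$ at $\theta$, as one sees by letting that group act on a complement of $\mathcal N\cap S$ in $\mathcal N$. An element $a$ of the kernel satisfies $(a-1)W\subset\mathcal N$, $(a-1)\mathcal N\subset S$ and $(a-1)S=0$. The kernel is thus unipotent, hence connected.

Consider
$$\Phi_x:\mathcal N_x^{2m}\to\mathcal G_x,\qquad\Phi_x(b_1,\dots,b_{2m})=\tau_{b_{2m}}\cdots\tau_{b_1}.$$
Its lowest nonconstant term is $\sum b_i^2\in\operatorname{Sym}^2\mathcal N_x$. So $\Phi_\theta$ is a submersion at small nonzero multiples of a basis of $\mathcal N_\theta$. Being polynomial, it is a submersion on a dense open set. Its image is dense, since $\mathcal G_\theta$ is irreducible.

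Call a tuple good for $E$ if each $b_i$ is good for $\tau_{b_{i-1}}\cdots\tau_{b_1}E$. This is the nonvanishing of finitely many real rational functions of the tuple. It holds when all $b_i$ equal a small nonzero multiple of $\bar e$, where $e\in E_\theta$ and $\sigma(e,\bar e)\ne0$; such an $e$ exists by Step 1. Hence the good tuples at which $\Phi_\theta$ is a submersion form a dense open set. Its image $\mathcal O$ is open and dense in $\mathcal G_\theta$. Define $\mathcal O'$ in the same way for $E'$.

The sets $\mathcal O$ and $\mathcal O'g(\theta)$ meet. So $\Phi_\theta(b)=\Phi_\theta(b')g(\theta)$ for tuples $b$, $b'$ which are good for $E$, $E'$ respectively, with $\Phi_\theta$ submersive at $b$. Extend $b'$ to a smooth section. Apply the implicit function theorem to the equation
$$\log\big(g(x)^{-1}\Phi_x(b'(x))^{-1}\Phi_x(b)\big)=0\quad\text{in }\operatorname{Sym}^2\mathcal N_x .$$
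It extends $b$ to a smooth section with $\Phi(b)=\Phi(b')g$. Then $\Phi(b)E=\Phi(b')E'$. By Step 3 the system of this bundle is equivalent both to $\zeta$ and to $\zeta'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
We compute $(\mathcal V,j)$ for the system of $M$. As $M$ is generic, $dz_1,\dots,dz_n$ are independent on $M$. Complete them to a basis of $\C T^*M$ by differentials $dw_1,\dots,dw_m$. The canonical one-form of $T^*M$ is then
$$\sum\pi_i\,dz_i+\sum\zeta_a\,dw_a .$$
The fields dual to the $dw_a$ annihilate the $z_i$, so they span $T^{0,1}M$. Thus $(\zeta_a)$ is the system of $M$, up to a change of frame. From $\sigma=\sum d\pi_i\wedge dz_i+\sum d\zeta_a\wedge dw_a$ we read
$$E^\perp=\{d\zeta=0\},\qquad E=\{d\zeta=dz=d\pi=0\}.$$
On $\Sigma\simeq\La_M$ we have $\xi=i\pi$. Therefore $(dz,i\,d\pi)$ identifies $\mathcal V$ with the holomorphic tangent bundle of $T^*\C^n$ along $\La_M$, with the form $-i\,d\xi\wedge dz$. Under this identification $j$ is the complex linear extension of the differential of the inclusion $\La_M\subset T^*\C^n$.

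If $\chi$ is the given contact transformation, then $\kappa=\chi|_{\La_M}$ and $g_0=d\chi$ satisfy the hypotheses of Proposition~\ref{key}. The theorem follows from Proposition~\ref{crit}. We have also shown that $s^--s^-\circ\chi$ is constant near $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Take $\chi$ from Proposition~\ref{normal}. Then (i) follows from Theorem~\ref{A} and Proposition~\ref{bdry}. Since $s^-\circ\chi=s^--s^-(p)$ near $p$, we also get (ii).
\end{proof}

\section{Proof of Theorem \ref{C}}

The conjugate linear Hodge star on $\bigwedge(T^{0,1}M)^*$ exchanges $\db_b$ and $\db_b^*$, up to signs and terms of order zero, and conjugation reverses covectors. So \eqref{SE} at $p$ in degree $k$ is equivalent to \eqref{SE} at $-p$ in degree $m-k$. This reduces (ii) to (i).

By Theorem~\ref{B} and the contact invariance of $T_q$, it remains to treat \eqref{DN} in degree $q$ on a domain $D$ which is pseudoconvex near $z_o$. We compute $T_q$ as in Lemma~\ref{same}. Catlin's theorem \cite{C83} (see also \cite{C87}) states the following: if \eqref{DN} holds in degree $q$, and maps $\gamma_j$ as in that lemma satisfy $|r\circ\gamma_j|\lesssim t_j^T$, then $\e\le1/T$. So the next proposition completes the proof.

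\begin{Pro}
Let $D$ be pseudoconvex near $z_o$ and let $1\le q\le n-1$. If \eqref{DN} fails in degree $q$, then $T_q\ge1/\e$.
\end{Pro}

The Bergman kernel is used as a source of weights in \cite{KZ12}. The Wronskian iterated below is the one behind the metric $(n+1)g-\operatorname{Ric}g$ of Kobayashi \cite{Ko}.

\begin{proof}
Take $r$ in graph form, as in Section 2. By Diederich--Forn\ae ss \cite{DF77} and translation, there is $\beta>0$ such that, for small $c$,
\begin{equation}\label{DF}
-A_c\,(c-r)^\beta\ \text{ is plurisubharmonic on $\{r<c\}$ near $z_o$.}
\end{equation}
Here the $A_c\cong1$ are translates of one smooth function. In particular $r$ satisfies the maximum principle on small analytic discs. Fix an integer $N>1/\e$, and an integer $L_0$ to be chosen in terms of $N$. Put $L=NL_0$. Implied constants may depend on $N$ and $L$, but exponents written $C_N$ depend only on $N$ and $n$.

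\emph{Step 1: a point and a $q$-plane.} Take $u$ as in \eqref{test}. Use a partition $\sum\varphi_i^2=1$ subordinate to balls of radius $\delta^\e$. Since $\no u^2\le\mathcal Q(u)^2$ is not enough here, we note that the forms constructed in Proposition~\ref{bdry} also satisfy $\no u^2\cong\int_{S_\delta}|u|^2$. Therefore
$$\sum\mathcal Q(\varphi_iu)^2\lesssim\mathcal Q(u)^2+\delta^{-2\e}\no u^2\lesssim\delta^{-2\e}\int_{S_\delta}|u|^2 .$$
Replacing $u$ by one of the $\varphi_iu$, we may assume that $u\neq0$ is supported in a ball $\B(z_*,\delta^\e)$ and satisfies \eqref{test} up to a constant. For $\psi$ smooth and plurisubharmonic near $\supp u$, with $|\psi|\le1$, the weighted basic estimate \cite[Ch.~2]{St} gives
$$\sum_{|K|=q-1}{}'\ \sum_{i,j}\int_D\psi_{z_i\bar z_j}u_{iK}\bar u_{jK}\lesssim\mathcal Q(u)^2 .$$
Hence each such $\psi$ has a point of $S_\delta\cap\supp u$ and a complex $q$-plane $W$ at which
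\begin{equation}\label{trace}
\tr_W\partial\db\psi\lesssim\delta^{-2\e}.
\end{equation}

Let $\Omega=\{r<\delta\}\cap\B(z_*,3\delta^\e)$, which is pseudoconvex, and $\Omega'=\{r<\delta/2\}\cap\B(z_*,2\delta^\e)$. Let $B:\Omega\to\ell^2$ be given by an orthonormal basis of the Bergman space $A^2(\Omega)$. Then $1\le|B|\lesssim\delta^{-n}$ on $\Omega'$. Put $Z=(1,\delta^{-\e}(z-z_*))$, and define holomorphic maps with values in Hilbert spaces by
\begin{equation}\label{wr}
F_0=Z\otimes B,\qquad F_{l+1}=F_l\otimes(F_l\wedge\partial_1F_l\wedge\dots\wedge\partial_nF_l).
\end{equation}
Let $\omega_l$ be the complex Hessian of $\log|F_l|^2$. Then
$$I\le\omega_0\le\omega_1\le\dots,\qquad|F_{l+1}|^2=|F_l|^{2n+4}\det\omega_l .$$
Together with Cauchy's estimates this gives $0\le\log|F_L|^2\lesssim|\log\delta|$ on $\Omega'$.

Mollify $\log|F_L|^2$ at a small multiple of the scale $\delta$, divide by a multiple of $|\log\delta|$, and apply \eqref{trace}. The average of $\tr_W\omega_L$ against one translate of the mollifier is then $O(\delta^{-2\e}|\log\delta|)$. By integration by parts, the same average of $\tr\omega_L$ is $O(\delta^{-2}|\log\delta|)$. By Chebyshev's inequality there is $a\in\Omega'$, with $|r(a)|\le2\delta$, such that
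\begin{equation}\label{pt}
\tr_W\omega_L(a)\lesssim\delta^{-2\e}|\log\delta|,\qquad\det\omega_L(a)\le\delta^{-3n}.
\end{equation}

\emph{Step 2: coordinates with controlled jets.} Put $\mu=\delta^{-3n/L_0}$. By \eqref{pt} there is $l\le L-N$ with $\det\omega_{l+N}(a)\le\mu\det\omega_l(a)$. In a suitable orthonormal basis we can write, near $a$,
$$F_l=g\,H_0,\qquad H_0=(1,t_1,\dots,t_n,\dots),\qquad g=\langle F_l,F_l(a)\rangle/|F_l(a)| .$$
Here $t=(t_1,\dots,t_n)$ are holomorphic coordinates centered at $a$, and the remaining components vanish to second order at $a$. Thus $\omega_l(a)=|dt|^2$.

Define $H_1,\dots,H_N$ by the recursion \eqref{wr}, with derivatives taken in $t$. Each $H_i$ is a nonvanishing holomorphic multiple of $F_{l+i}$. Hence $|H_{i+1}(0)|^2\le\mu|H_i(0)|^{2n+4}$, and $|H_N(0)|\le\mu^{C_N}$.

On the other hand, suppose that $1,t_1,\dots,t_n,\phi$ are components of $H_i$. Then $1$ and $\pm\partial\phi/\partial t_j$ are components of its Wronskian. So $1,t_1,\dots,t_n,\phi,\pm\partial\phi/\partial t_j$ are components of $H_{i+1}$. By induction, every derivative of $H_0$ of order at most $N$ occurs, up to signs, as a block of components of $H_N$. Its norm at $0$ is therefore at most $\mu^{C_N}$.

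Now $F_l$ is the tensor product of $Z$, $B$ and further factors, and $g$ factors accordingly. Contract $H_0$ with the unit vectors in the directions of all factors but one at $a$. We get the same bounds for the derivatives of $B/g_B$ and $Z/g_Z$, where $g_B=\langle B,B(a)\rangle/|B(a)|$ and $g_Z$ is defined likewise. The first component of $Z/g_Z$ is at least $\frac13$ at $a$. Consequently the $t$-derivatives at $0$, of order at most $N$, of
\begin{equation}\label{fun}
\delta^{-\e}(z-a)\qquad\text{and}\qquad f/g_B\quad(f\in A^2(\Omega),\ \no f\le1)
\end{equation}
are $O(\mu^{C_N})$.

Consider the germ of manifold $\{t\in dt_a(W)\}$, which is tangent to $W$ at $a$. Parametrize it by the orthogonal projection $\tau$ of $\delta^{-\e}(z-a)$ to $W$. By \eqref{pt}, $|dt/d\tau|\lesssim|\log\delta|^{1/2}$ at $0$. By the formulas for the derivatives of an inverse map, the $\tau$-derivatives at $0$, of order at most $N$, of the functions \eqref{fun} are $O((\mu|\log\delta|)^{C_N})$. We choose $L_0$ so large that they are at most $\delta^{-1/N}$ for small $\delta$. The Taylor polynomial of degree $N$ of the parametrization has the form
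$$\gamma(\tau)=a+\delta^\e(\tau+P(\tau)),\qquad P:W\to W^\perp,\quad P=O(|\tau|^2).$$
The coefficients of $P$ are $O(\delta^{-1/N})$, and
\begin{equation}\label{jet}
|\partial_\tau^\alpha((f/g_B)\circ\gamma)(0)|\le\delta^{-1/N}\no f,\qquad|\alpha|\le N,\quad f\in A^2(\Omega).
\end{equation}

\emph{Step 3: $r\circ\gamma<2\delta$ for $|\tau|\le\varrho:=\delta^{(n+3)/N}$.} Suppose not. Restrict $\gamma$ to the complex line through $0$ and an offending point, and let $\tau$ now denote a unitary coordinate on this line. By the maximum principle there are $\tau_0,\dots,\tau_N$ with $|\tau_j|=(j+1)\varrho$ and $r(\gamma(\tau_j))\ge2\delta$. Put
$$f_0(\tau)=\frac{\tau^N}{\prod_j(\tau-\tau_j)}=\sum_j\frac{c_j}{\tau-\tau_j}.$$
The $\tau_j$ are $\varrho$-separated, so $|c_j|\lesssim1$. If $\gamma(\tau)\in\Omega$, then $|\tau|\le6$ and $r(\gamma(\tau))<\delta$. On $|\tau|\le6$ we have $|\gamma'|\lesssim\delta^{\e-1/N}\le1$. Hence $|\tau-\tau_j|\gtrsim\delta$ and $|f_0|\lesssim\delta^{-1}$ on $\gamma^{-1}(\Omega)$.

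The curve is a polynomial graph. A volume preserving shear straightens it and keeps $\Omega$ uniformly bounded. The Ohsawa--Takegoshi theorem \cite{OT} therefore gives $f\in A^2(\Omega)$ with $f\circ\gamma=f_0$ and $\no f\lesssim\delta^{-1}$. Now $f_0$ vanishes to order $N$ at $0$, and $|g_B(a)|=|B(a)|\lesssim\delta^{-n}$. So
$$|\partial_\tau^N((f/g_B)\circ\gamma)(0)|\gtrsim\delta^n\varrho^{-N-1}\ge\delta^{-3}.$$
This contradicts \eqref{jet}.

\emph{Step 4: the order of contact.} Put $\tilde\gamma(\tau)=\gamma(\varrho\tau)$ on the unit ball of $W$. Since $\varrho\,\delta^{-1/N}\to0$, all singular values of $d\tilde\gamma$ are $\cong\delta^\e\varrho$. By Step 3, \eqref{DF} and the mean value inequality,
$$\int_{\B^q}(2\delta-r\circ\tilde\gamma)^\beta\lesssim(2\delta-r(a))^\beta\lesssim\delta^\beta .$$
Expanding $r$ at $a$ to order $N$, we see that $r\circ\tilde\gamma$ is within $O(\delta)$ of a real polynomial of degree at most $N^2$. On such polynomials the $L^\beta$ quasinorm is equivalent to the sup norm. Hence $|r\circ\tilde\gamma|\lesssim\delta$, with a constant independent of $V$.

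Let $V$ shrink to $z_o$, taking $\delta$ small enough at each stage. The maps $\tilde\gamma$ show that $T_q\ge(\e+(n+3)/N)^{-1}$. Now let $N\to\infty$.
\end{proof}

\section{Proof of Corollaries \ref{c1} and \ref{c2}}

\begin{proof}[Proof of Corollary~\ref{c1}]
Let $D'=\{r'<0\}$ be the pseudoconvex domain of Theorem~\ref{B}, and let $G'$ be the map associated with $r'$ as in Section 2.

(i) For $k<s^-$ the corresponding estimate on $D'$ is vacuous. For $k>s^-$ it is enough to show that $D'$ has finite D'Angelo type at $z_o'$. Indeed, \cite{C87} then gives an estimate in degree $1$, so $T_q\le T_1<\infty$ and Theorem~\ref{C} applies.

Let $\gamma'$ be a germ of curve at $z_o'$ of multiplicity $\nu$, with $r'\circ\gamma'=O(|\tau|^\lambda)$ for an integer $\lambda>2\nu$. By \eqref{gauss}, every Taylor monomial of $G'\circ\gamma'$ which contains $\bar\tau$ has degree at least $\lambda/2$. So $G'\circ\gamma'=\xi'+O(|\tau|^{\lambda/2})$ with $\xi'$ a holomorphic polynomial. The curve $(\gamma',\xi')$ has multiplicity $\nu$, and $\rho=O(|\tau|^\lambda)$ along it. The same holds for its preimage $(\gamma,\xi)$ under the contact transformation. By \eqref{rho} and $\lambda/2>\nu$, the curve $\gamma$ has multiplicity $\nu$ and $r\circ\gamma=O(|\tau|^\lambda)$. Thus $\lambda/\nu$ does not exceed the type of $M$.

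(ii) Put $q=k-s^-$. Complex $q$-manifolds in $\hL$ arbitrarily near $\hat p$ give $T_q=\infty$. Conversely, suppose that no estimate holds. The boundary of $D'$ is real analytic and pseudoconvex. By \cite{K79,DF78} it contains complex $q$-manifolds arbitrarily near $z_o'$. By \eqref{gauss}, $G'$ is holomorphic on them. The contact transformation carries their lifts back to complex $q$-manifolds in $\hL$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c2}]
By the duality at the beginning of Section 5, it suffices to consider $k<s$ and $k=s+1$. For $k<s$ we use Theorem~\ref{B}(i). For $k=s+1$ and $s^-$ constant we use Theorem~\ref{C}.

If $s^-$ is not constant, there are points arbitrarily near $p$ where $s^-=s+1$, and the Levi form is nondegenerate at these points. At such a point, $m$ applications of Lemmas~\ref{inv} and~\ref{red} reduce degree $s+1$ to degree $0$ for the empty system. This system is obstructed, by a Gaussian wave packet. So \eqref{SE} fails at these points for every $\e$. Since \eqref{SE} is an open condition, it fails at $p$.
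\end{proof}

\end{document}
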